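\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\bbC{{\mathbb C}}
\newcommand\bbP{{\mathbb P}}
\newcommand\bbZ{{\mathbb Z}}
\newcommand\tX{{\widetilde X}}
\newcommand\so{\mathfrak{so}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
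\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Unstable tangent bundles and semisimple automorphism groups]{Unstable tangent bundles on Fano manifolds of Picard number one with semisimple automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\geq 6$, we construct Fano manifolds $X$ of Picard number one, dimension $(m+1)(m+2)/2$ and index $m+2$ such that $\Aut^0(X)\cong\SL_2(\bbC)$ and $T_X$ is not semi-stable. Thus the stability conjecture for tangent bundles fails even when the obstructions of Matsushima and Futaki both vanish. These manifolds form a locally complete family with $\binom{2m+1}{m-1}-m(2m+1)-1$ moduli. We determine the Harder--Narasimhan filtration of $T_X$ and the isomorphisms between members of the family. We also show that the K\"ahler--Ricci flow on every member converges to one and the same singular soliton.
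\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A K\"ahler--Einstein metric on a Fano manifold $X$ has three classical consequences: the group $\Aut(X)$ is reductive (Matsushima), the Futaki invariant vanishes, and the tangent bundle is semi-stable (Kobayashi, L\"ubke). When $X$ has Picard number one, the last property was long conjectured to hold without any further assumption. In this setting it is defined as follows.

\begin{defn}
Let $X$ be a projective manifold with $\Pic(X)=\bbZ\cO_X(1)$ and $\cO_X(1)$ ample. The \emph{degree} of a non-zero torsion-free sheaf $\cE$ is the integer $d$ with $\det(\cE)\cong\cO_X(d)$, and its \emph{slope} is $\mu(\cE)=d/\rk(\cE)$. We call $\cE$ \emph{stable} (resp.\ \emph{semi-stable}) if $\mu(\cG)<\mu(\cE)$ (resp.\ $\leq$) for all subsheaves $\cG$ with $0<\rk(\cG)<\rk(\cE)$.
\end{defn}

Stability of $T_X$ holds in index one \cite{Rei77}, in dimension at most five \cite{PW95,Hwa98}, and for homogeneous spaces \cite{AB10}. It also holds for complete intersections of dimension at least three, cut out by equations of degree at least two, in irreducible Hermitian symmetric spaces of compact type \cite{PW95,Liu21}. The general conjecture was disproved by Kanemitsu, using the two-orbit varieties classified by Pasquier \cite{Pas09}.

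\begin{thm}[{\cite{Kan21}}]\label{thm:Kanemitsu}
The smooth horospherical varieties of Picard number one of types $(B_m,\varpi_{m-1},\varpi_m)$, $m\geq4$, and $(F_4,\varpi_2,\varpi_3)$ have tangent bundles which are not semi-stable.
\end{thm}

To our knowledge these are the only counterexamples in the literature; see \cite{CL26} for a recent discussion. They are very special. Each is almost homogeneous and locally rigid \cite{PP10}, carries a K\"ahler--Ricci soliton \cite{Del20}, and has a non-reductive automorphism group. In particular, Matsushima's theorem already excludes a K\"ahler--Einstein metric on them. One could therefore hope that the conjecture holds as soon as the obstructions of Matsushima and Futaki vanish, or at least that it fails only for isolated manifolds. We show that neither is true.

\begin{thm}\label{thm:main}
For every $m\geq6$ there is a Fano manifold $X$ of Picard number one, dimension $(m+1)(m+2)/2$ and index $m+2$ with the following properties.
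\begin{enumerate}
\item $\Aut^0(X)\cong\SL_2(\bbC)$. In particular, $\Aut(X)$ is reductive and the Futaki invariant of $X$ vanishes.
\item $T_X$ is not semi-stable. Its Harder--Narasimhan filtration is $0\subset\cF\subset T_X$, where $\cF$ is the rank three foliation by $\SL_2(\bbC)$-orbits. Both $\cF$ and $T_X/\cF$ are stable, and
\[\mu(\cF)=\frac13>\frac{2}{m+1}=\mu(T_X).\]
\end{enumerate}
\end{thm}

The construction starts from a vector space $V$ of dimension $2m+1$ with a non-degenerate quadratic form. It assigns a manifold $X_\omega$ to every $\omega$ in a dense open subset $\Lambda^\circ$ of $\Lambda=\wedge^{m-1}V^*$ (Definition \ref{def:regular}). Our second result describes this family.

\begin{thm}\label{thm:moduli}
Let $m\geq6$ and $\omega\in\Lambda^\circ$. Then $X_\omega$ has the properties stated in Theorem \ref{thm:main}, and the following hold.
\begin{enumerate}
\item Every small deformation of $X_\omega$ is isomorphic to $X_{\omega'}$ for some $\omega'\in\Lambda^\circ$, and
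\[h^1(X_\omega,T_{X_\omega})=\binom{2m+1}{m-1}-m(2m+1)-1.\]
\item For $\omega'\in\Lambda^\circ$, we have $X_{\omega'}\cong X_\omega$ if and only if $\omega'\in\bbC^*\cdot\SO(V)\cdot\omega$.
\end{enumerate}
\end{thm}

For $m=6$ we get manifolds of dimension $28$ and index $8$ depending on $1208$ moduli. Unlike the varieties of Theorem \ref{thm:Kanemitsu}, our examples do not admit the usual substitutes for a K\"ahler--Einstein metric, and the K\"ahler--Ricci flow has no smooth limit.

\begin{thm}\label{thm:flow}
Let $m\geq6$ and $\omega\in\Lambda^\circ$. Then $X_\omega$ admits no K\"ahler--Ricci soliton and no extremal K\"ahler metric. The Gromov--Hausdorff limit of the normalized K\"ahler--Ricci flow on $X_\omega$ is a singular Fano variety which depends only on $m$.
\end{thm}

K-unstable Fano manifolds of Picard number one were first found by Fujita \cite{Fuj17}. Fano manifolds without solitons, and singular limits of the flow, were found in higher Picard number by Delcroix \cite{Del20} and by Li--Tian--Zhu \cite{LTZ}. For the general relation between K-stability and the tangent sheaf, see Xu--Zhuang \cite{XZ26}.

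Let us describe the construction. The orthogonal Grassmannian $Y=\OG(m-1,V)$ carries a spinor bundle $\cS$ of rank two with $\det(\cS)=\cO_Y(1)$. Kanemitsu's variety of type $B_m$ compactifies the total space of $\cS$ with a boundary of codimension $m$, and its tangent bundle is destabilized by the projection to $Y$. We take from \cite{Pas09,Kan21} the base $Y$, the bundle $\cS$, and the idea of contracting the divisor at infinity. The new step is to replace the total space of $\cS$ by the family of affine quadrics
\[X^\circ=\{(y,s_1,s_2)\mid y\in Y,\ s_1,s_2\in\cS_y,\ s_1\wedge s_2=\omega(y)\}.\]
This variety again has a smooth compactification with a boundary of codimension $m$, and the relative tangent sheaf again has degree one. However, the equation is not preserved by translation by sections of $\cS$, so the unipotent radical of the automorphism group disappears. A general $\omega$ also removes the symmetries coming from $Y$.

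We do not decide whether a Fano manifold of Picard number one with \emph{finite} automorphism group can have an unstable tangent bundle. Our examples satisfy the weaker conjecture that $T_X$ is simple (Proposition \ref{prop:simple}), which Hong \cite{Hon21} verified for the horospherical varieties.

Section \ref{sec:prelim} collects facts on orthogonal Grassmannians. The manifolds $X_\omega$ are constructed in Section \ref{sec:construction}, and the Harder--Narasimhan filtration is computed in Section \ref{sec:HN}. In Section \ref{sec:def} we compute the cohomology of the tangent bundle and prove Theorems \ref{thm:main} and \ref{thm:moduli}. Theorem \ref{thm:flow} is proved in Section \ref{sec:flow}.

\subsection*{Convention}
We work over $\bbC$, and $m\geq6$ is fixed. For a vector bundle $\cE$, we write $\bbP(\cE)$ for the bundle of lines in $\cE$. Line bundles are sometimes written additively. We use freely that tensor, symmetric and exterior powers of semi-stable bundles, and their tensor products, are semi-stable \cite[Chapter 3]{HL10}.

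\section{Orthogonal Grassmannians and the spinor bundle}\label{sec:prelim}

\subsection{Two projective bundle structures}
We write the weights of $\Spin(V)$ in the usual coordinates. The positive roots are $\varepsilon_i$ and $\varepsilon_i\pm\varepsilon_j$ $(i<j)$, and
\[\varpi_{m-1}=(1,\dots,1,0),\qquad \varpi_m=(\tfrac12,\dots,\tfrac12),\qquad \rho=(m-\tfrac12,\dots,\tfrac32,\tfrac12).\]
Let $Y=\OG(m-1,V)$ and $Z=\OG(m,V)$ be the varieties of isotropic subspaces of dimensions $m-1$ and $m$, with tautological subbundles $\cR_Y$ and $\cR_Z$. Their Picard groups are generated by the ample line bundles $\cO_Y(1)$ and $\cO_Z(1)$ of weights $\varpi_{m-1}$ and $\varpi_m$. We have $\det\cR_Y^*=\cO_Y(1)$, $\det\cR_Z^*=\cO_Z(2)$ and
\[\dim Y=\frac{(m-1)(m+4)}2,\qquad -K_Y=\cO_Y(m+1),\qquad H^0(Y,\cO_Y(1))=\Lambda.\]
The bundle $T_Y$ is stable \cite{AB10}. By \cite{Bot57,Dem77},
\begin{equation}\label{eq:TY}
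\Aut(Y)=\SO(V),\qquad H^0(Y,T_Y)=\so(V),\qquad H^i(Y,T_Y)=0\quad(i>0).
\end{equation}

Let $\Phi\subset Y\times Z$ be the variety of flags, with projections $p\colon\Phi\to Y$ and $q\colon\Phi\to Z$. Then $p$ is a $\bbP^1$-bundle, and $q^*\cO_Z(1)$ has degree one on its fibres. Likewise $q$ is a $\bbP^{m-1}$-bundle, $p^*\cO_Y(1)$ has degree one on its fibres, and
\begin{equation}\label{eq:qpush}
q_*p^*\cO_Y(1)=\wedge^{m-1}\cR_Z^*\cong\cR_Z(2).
\end{equation}
The \emph{spinor bundle} is $\cS=p_*q^*\cO_Z(1)$. It is the irreducible homogeneous bundle of highest weight $\varpi_m$, so it is globally generated. Its two weights are $(\frac12,\dots,\frac12,\pm\frac12)$. Hence $\det\cS=\cO_Y(1)$ and $\cS^*\cong\cS(-1)$. The kernel of $p^*\cS\to q^*\cO_Z(1)$ gives an identification
\begin{equation}\label{eq:taut}
\Phi=\bbP(\cS),\qquad \cO_{\bbP(\cS)}(-1)=p^*\cO_Y(1)\otimes q^*\cO_Z(-1).
\end{equation}

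\subsection{Vanishing results}
Let $\cE$ be an irreducible homogeneous bundle of highest weight $\lambda$. We use the following parts of Bott's theorem \cite{Bot57}. If $\lambda$ is dominant, then $H^0(\cE)$ is the simple module of highest weight $\lambda$ and the higher cohomology vanishes. If $\lambda$ is not dominant, then $H^0(\cE)=0$. If $\lambda+\rho$ is orthogonal to a root, then all cohomology of $\cE$ vanishes.

\begin{lemma}\label{lem:Bott}\leavevmode
\begin{enumerate}
\item The bundles $\cS^*$ and $\mathcal End_0(\cS)\cong(\Sym^2\cS^*)(1)$ on $Y$, and the bundle $\cR_Z^*(-1)$ on $Z$, have no cohomology.
\item $\cS$ is stable and $H^i(Y,\cS)=0$ for $i>0$.
\item $H^0(Y,\Omega^1_Y\otimes\cS)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The highest weights in (1) are $(-\frac12,\dots,-\frac12,\frac12)$, $(0,\dots,0,1)$ and $(\frac12,-\frac12,\dots,-\frac12)$. In the first two cases the last two coordinates of $\lambda+\rho$ are equal. In the third case the last coordinate is zero.

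The bundle $\cS$ has rank two and degree one, and $H^0(Y,\cS(-1))=0$ by (1). So it is stable. Its highest weight is dominant, which gives the rest of (2).

The bundle $\Omega^1_Y$ has a homogeneous filtration with quotients $\wedge^2\cR_Y$ and $\cR_Y\otimes(\cR_Y^\perp/\cR_Y)$. After tensoring with $\cS$, every irreducible summand of these quotients has a highest weight with $\lambda_{m-1}=-\frac12$. Such a weight is not dominant, and (3) follows.
\end{proof}

\begin{defn}\label{def:regular}
Let $\Lambda^\circ\subset\Lambda$ be the set of non-zero $\omega$ such that
\begin{enumerate}[label=(\alph*)]
\item the divisor $Y_\omega=\{\omega=0\}\subset Y$ is smooth;
\item the only $x\in\so(V)$ with $x\cdot\omega\in\bbC\omega$ is $x=0$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:nonempty}
The set $\Lambda^\circ$ is Zariski open and non-empty.
\end{lemma}

\begin{proof}
Both conditions are open, and (a) holds generically by Bertini's theorem. By \cite{AVE67}, a representation of a simple group whose Dynkin index exceeds that of the adjoint representation has finite generic stabilizer. For $\Lambda$ the ratio of the two indices is $\binom{2m-1}{m-2}/(2m-1)>1$. Moreover, a general $\omega$ satisfies $(\omega,\omega)\neq0$ for the invariant quadratic form on $\Lambda$. Since $(x\cdot\omega,\omega)=0$, the relation $x\cdot\omega\in\bbC\omega$ then gives $x\cdot\omega=0$, and so $x=0$.
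\end{proof}

\section{Construction of the Fano manifolds}\label{sec:construction}

In this section $\omega$ is either an element of $\Lambda^\circ$ or zero. The case $\omega=0$ is needed only in Section \ref{sec:flow}.

\subsection{A quadric bundle and its contraction}
Put $W=\bbC^2$, $\cV=\cO_Y\oplus(\cS\otimes W)$ and $P=\bbP(\cV)$. Let $\pi\colon P\to Y$ be the projection; its restrictions are denoted by the same letter. Write $\xi=\cO_P(1)$ and $h=\pi^*\cO_Y(1)$. The tautological inclusion $\cO_P(-1)\to\pi^*\cV$ has components
\[t\in H^0(P,\xi),\qquad s=(s_1,s_2),\quad s_i\in H^0(P,\pi^*\cS\otimes\xi).\]
We define
\[f_\omega=s_1\wedge s_2-\omega t^2\in H^0(P,2\xi+h),\qquad \tX=\tX_\omega=\{f_\omega=0\}\subset P.\]
The group $\SL(W)$ acts faithfully on $\tX$. Put $E=\tX\cap\{t=0\}$ and $X^\circ=\tX\setminus E$. Note that $E$ does not depend on $\omega$.

\begin{lemma}\label{lem:smooth}
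The variety $\tX$ has dimension $n=(m+1)(m+2)/2$, and
\begin{equation}\label{eq:canonical}
-K_{\tX}=3\xi+(m+2)h.
\end{equation}
If $\omega\in\Lambda^\circ$, it is smooth. If $\omega=0$, its singular locus is $\{s=0\}\cong Y$, along which it is locally the product of $Y$ with a three-dimensional ordinary double point.
\end{lemma}

\begin{proof}
The fibres of $\tX\to Y$ are irreducible quadrics in $\bbP^4$. So $\tX$ is irreducible of dimension $\dim Y+3=n$. Since $\det\cV=\cO_Y(2)$, we have $-K_P=5\xi+(m+3)h$, and \eqref{eq:canonical} follows by adjunction.

The quadratic form $s_1\wedge s_2$ on $\cS\otimes W$ is non-degenerate, so $\tX\to Y$ is smooth wherever $s\neq0$. At a point of $\tX$ with $s=0$ we have $t\neq0$, $\omega=0$ and $df_\omega=-t^2d\omega$. This is non-zero if $Y_\omega$ is smooth. The statement for $\omega=0$ is clear from the equation.
\end{proof}

We use the criterion of Fujiki and Nakano \cite{Nak71,FN72}. Suppose that a smooth divisor $E$ in a complex manifold is a projective space bundle over a manifold $B$, and that $\cO(E)$ restricts to $\cO(-1)$ on the fibres. Then the manifold is the blow-up of a complex manifold along a submanifold isomorphic to $B$, with exceptional divisor $E\to B$.

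\begin{prop}\label{prop:contraction}
There is a projective variety $X=X_\omega$, containing $B=Z\times\bbP^1$ in its smooth locus, such that $\tX$ is the blow-up $\varphi\colon\tX\to X$ along $B$, with exceptional divisor $E$. Moreover:
\begin{enumerate}
\item $B$ has codimension $m$, and $N_{B/X}\cong\cR_Z^*(-1)\boxtimes\cO_{\bbP^1}(1)$;
\item there is an ample line bundle $\cO_X(1)$ such that $\varphi^*\cO_X(1)=\xi+h$ and $-K_X=\cO_X(m+2)$;
\item if $\omega\in\Lambda^\circ$, then $X$ is smooth and $\Pic(X)=\bbZ\cO_X(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
The divisor $E$ is the bundle of tensors of rank one in $\bbP(\cS\otimes W)$. Thus $E=\bbP(\cS)\times\bbP(W)=\Phi\times\bbP^1$, and \eqref{eq:taut} gives
\begin{equation}\label{eq:normalE}
\cO_E(E)=\xi|_E=\bigl(p^*\cO_Y(-1)\otimes q^*\cO_Z(1)\bigr)\boxtimes\cO_{\bbP^1}(1).
\end{equation}
The map $q\times\mathrm{id}\colon E\to B$ is a $\bbP^{m-1}$-bundle, and $\cO_E(E)$ has degree $-1$ on its fibres. As $E$ lies in the smooth locus of $\tX$, the criterion yields a blow-down $\varphi\colon\tX\to X$ onto a compact normal complex space. The conormal bundle of $B$ is $\varphi_*\cO_E(-E)$, which equals $\cR_Z(1)\boxtimes\cO_{\bbP^1}(-1)$ by \eqref{eq:qpush} and \eqref{eq:normalE}. This proves (1).

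The bundle $\cV^*(1)\cong\cO_Y(1)\oplus(\cS\otimes W^*)$ is globally generated. Hence so is $L=\xi+h$. Let $C\subset\tX$ be an irreducible curve with $L\cdot C=0$. Since $L$ is $\pi$-ample, $h\cdot C>0$. Then $E\cdot C=-h\cdot C<0$, so $C\subset E$. By \eqref{eq:normalE}, $L|_E$ is the pull-back of an ample line bundle on $B$. Therefore $|L|$ and $\varphi$ contract the same curves, and the morphism given by $|L|$ factors through a finite map from $X$ to a projective space. So $X$ is projective, and $L$ descends to an ample line bundle $\cO_X(1)$. On $X^\circ=X\setminus B$ the bundle $\xi$ is trivial and $\cO_X(1)=h$. Now (2) follows from \eqref{eq:canonical}, because $B$ has codimension at least two.

Let $\omega\in\Lambda^\circ$. Then $X$ is smooth by Lemma \ref{lem:smooth}. The divisor $D^\circ=\{\pi^*\omega=0\}\subset X^\circ$ is a locally trivial bundle over the connected manifold $Y_\omega$, whose fibre is the cone of singular $2\times2$ matrices. So it is reduced and irreducible, and its closure $D\subset X$ belongs to $|\cO_X(1)|$. The complement $X^\circ\setminus D^\circ$ is a Zariski locally trivial principal $\SL(W)$-bundle over $Y\setminus Y_\omega$. The coordinate ring of $\SL_2$ is factorial over any field, and $\Pic(Y\setminus Y_\omega)=0$. Hence $\Pic(X^\circ\setminus D^\circ)=0$, and $D$ generates $\Pic(X)$.
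\end{proof}

\subsection{Sections of line bundles}
For integers $a\geq0$ and $j$, put
\[\cH_a=\Sym^a\cS^*\otimes\Sym^aW^*\subset\Sym^a(\cS^*\otimes W^*),\qquad M_{j,a}=H^0(Y,\cH_a(j)).\]

\begin{lemma}\label{lem:sections}\leavevmode
\begin{enumerate}
\item $\pi_*\cO_{X^\circ}\cong\bigoplus_{a\geq0}\cH_a$ as $\cO_Y$-modules.
\item $H^0(X,\cO_X(j))=\bigoplus_{a=0}^jM_{j,a}\,t^{j-a}$. The sections with $\ord_E\geq k$ form the sum of the terms with $j-a\geq k$.
\item The associated graded ring of $\bigoplus_jH^0(X_\omega,\cO(j))$ with respect to $\ord_E$ is $\bigoplus_jH^0(X_0,\cO(j))$, with the second grading given by the exponent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=s_1\wedge s_2$. By Cauchy's formula,
\[\Sym^b(\cS^*\otimes W^*)=\bigoplus_{0\leq i\leq b/2}\delta^i\cdot\cH_{b-2i}(-i).\]
So, locally on $Y$, multiplication identifies $\Sym\cV^*$ with $(\bigoplus_a\cH_a)\otimes\cO_Y[\delta,t]$. Dividing by $f_\omega=\delta-\omega t^2$ eliminates $\delta$, and we get
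\[\pi_*\cO_{\tX}(l\xi)=\bigoplus_{a=0}^l\cH_a\,t^{l-a}.\]
Setting $t=1$ gives (1). The sections of $j(\xi+h)$ vanishing to order at least $k$ along $E$ are the elements of $t^kH^0(\tX,(j-k)\xi+jh)$, which gives (2).

Finally, the product of local sections of $\cH_a$ and $\cH_b$ is a section of $\cH_{a+b}$ plus a multiple of $\delta$. On $\tX_\omega$ we have $\delta=\omega t^2$, so the second term has higher order along $E$. On $\tX_0$ it is zero. This proves (3).
\end{proof}

\section{The Harder--Narasimhan filtration of the tangent bundle}\label{sec:HN}

In this section and the next, $\omega\in\Lambda^\circ$ and $X=X_\omega$.

\subsection{The destabilizing foliation}
The locus $\{s=0\}\subset X^\circ$ is isomorphic to $Y_\omega$ and has codimension four. Let $U\subset X^\circ$ be its complement. Then $X\setminus U$ has codimension at least two, and $\pi\colon U\to Y$ is smooth. On $U$ we have exact sequences of vector bundles
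\begin{gather}
0\longrightarrow T_{U/Y}\longrightarrow T_U\longrightarrow\pi^*T_Y\longrightarrow0,\label{eq:rel}\\
0\longrightarrow T_{U/Y}\longrightarrow\pi^*\cS\otimes W\xrightarrow{\ \beta\ }\pi^*\cO_Y(1)\longrightarrow0,\label{eq:beta}
\end{gather}
where $\beta(u_1,u_2)=u_1\wedge s_2+s_1\wedge u_2$. Let $\cF\subset T_X$ be the saturated subsheaf extending $T_{U/Y}$. The fibres of $X^\circ$ over $Y\setminus Y_\omega$ are orbits of $\SL(W)$, so $\cF$ is the foliation by orbits. By \eqref{eq:beta}, it has rank three and degree $2-1=1$. Since $m\geq6$, we obtain
\begin{equation}\label{eq:slopes}
\mu(\cF)=\frac13>\frac2{m+1}=\frac{m+2}{n}=\mu(T_X).
\end{equation}
Thus $T_X$ is not semi-stable.

\subsection{Stability of the factors}
For a vector bundle $\cE$ on $Y$, let $\cE_X$ be the reflexive sheaf on $X$ which extends $\pi^*\cE|_U$. Then $\mu(\cE_X)=\mu(\cE)$, and Lemma \ref{lem:sections}(1) gives
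\begin{equation}\label{eq:H0}
H^0(X,\cE_X)=\bigoplus_{a\geq0}H^0(Y,\cE\otimes\Sym^a\cS^*)\otimes\Sym^aW^*.
\end{equation}

\begin{lemma}\label{lem:pullback}
If $\cE$ is a stable vector bundle on $Y$, then $\cE_X$ is stable.
\end{lemma}

\begin{proof}
Suppose that $\cG\subset\cE_X$ has rank $0<r<\rk(\cE)$ and degree $j\geq r\mu(\cE)$. Its determinant gives a non-zero section $\sigma$ of $((\wedge^r\cE)(-j))_X$ which is decomposable at a general point. By Lemma \ref{lem:Bott}(2), the bundle $(\wedge^r\cE)(-j)\otimes\Sym^a\cS^*$ is semi-stable of slope $r\mu(\cE)-j-a/2$. For $a>0$ this slope is negative, so the bundle has no sections. By \eqref{eq:H0}, $\sigma$ is therefore the pull-back of a section of $(\wedge^r\cE)(-j)$ on $Y$. That section is generically decomposable, so it defines a saturated subsheaf of $\cE$ of rank $r$ and degree at least $j$. This contradicts the stability of $\cE$.
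\end{proof}

\begin{prop}\label{prop:HN}
The sheaves $\cF$ and $T_X/\cF$ are stable, and $0\subset\cF\subset T_X$ is the Harder--Narasimhan filtration of $T_X$.
\end{prop}

\begin{proof}
By \eqref{eq:rel}, the double dual of $T_X/\cF$ is $(T_Y)_X$. It is stable by Lemma \ref{lem:pullback}.

By \eqref{eq:beta}, $\cF$ is a subsheaf of $\cS_X\otimes W$, and $\cS_X$ is stable of slope $1/2$ by the same lemma. So subsheaves of $\cF$ of rank one have degree at most $0$, and those of rank two have degree at most $1$. It remains to exclude a reflexive subsheaf $\cG$ of rank two and degree $1$. Such a $\cG$ is stable of slope $1/2$, so a non-zero projection $\cG\to\cS_X$ is an isomorphism. As $\cS_X$ is simple, we get $\cG=\cS_X\otimes w$ for a non-zero constant vector $w=(w_1,w_2)\in W$. Then, for every local section $u$ of $\pi^*\cS$,
\[0=\beta(w_1u,w_2u)=u\wedge(w_1s_2-w_2s_1).\]
This is impossible, since $s_1$ and $s_2$ are linearly independent at a general point. Hence $\cF$ is stable. The last assertion follows from \eqref{eq:slopes}.
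\end{proof}

\begin{prop}\label{prop:simple}
The bundle $T_X$ is simple.
\end{prop}

\begin{proof}
An endomorphism $\theta$ of $T_X$ preserves $\cF$ and acts on it by a scalar, which we may assume to be zero. It also acts on $(T_Y)_X$ by a scalar. If this scalar were non-zero, $\theta$ would have two distinct eigenvalues and $T_X$ would decompose. But the tangent bundle of a Fano manifold of Picard number one is indecomposable \cite[Proposition 3.1]{CP02}. So $\theta$ comes from a map $T_X/\cF\to\cF\subset\cS_X\otimes W$.

Now apply \eqref{eq:H0} to $\cE=\Omega^1_Y\otimes\cS$. The term $a=0$ vanishes by Lemma \ref{lem:Bott}(3). For $a>0$ the bundle $\cE\otimes\Sym^a\cS^*$ is semi-stable of negative slope. Hence $\theta=0$.
\end{proof}

\section{Vector fields and deformations}\label{sec:def}

\subsection{Cohomology of the tangent bundle}
We first pass from $X$ to $\tX$.

\begin{lemma}\label{lem:blowup}
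The differential of $\varphi$ induces isomorphisms
\[H^i(\tX,T_{\tX})\cong H^i(\tX,\varphi^*T_X)=H^i(X,T_X)\qquad\text{for all }i.\]
\end{lemma}

\begin{proof}
The cokernel of the injection $T_{\tX}\to\varphi^*T_X$ is the bundle $\cQ=\varphi^*N_{B/X}/\cO_E(E)$ on $E$ \cite[Lemma 15.4]{Ful98}. The line bundle $\cO_E(E)$ has no cohomology on the fibres of $E\to B$. Hence $H^i(E,\cQ)\cong H^i(B,N_{B/X})$. These groups vanish by Proposition \ref{prop:contraction}(1), Lemma \ref{lem:Bott}(1) and the K\"unneth formula.
\end{proof}

\begin{prop}\label{prop:cohomology}
We have
\[H^0(X,T_X)=\mathfrak{sl}(W),\qquad H^1(X,T_X)\cong\Lambda/(\bbC\omega+\so(V)\cdot\omega).\]
Moreover, the Kodaira--Spencer map $\Lambda\to H^1(\tX,T_{\tX})$ of the family $(\tX_{\omega'})_{\omega'\in\Lambda^\circ}$ is surjective.
\end{prop}

\begin{proof}
By Lemma \ref{lem:blowup} we may work on $\tX$. Put $\cN=\cO_P(2\xi+h)$ and $\Sigma=H^0(Y,\cS)$. We use the sequence
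\begin{equation}\label{eq:normal}
0\longrightarrow T_{\tX}\longrightarrow T_P|_{\tX}\longrightarrow\cN|_{\tX}\longrightarrow0.
\end{equation}

\emph{Step 1. The middle term.} The relative Euler sequence gives $\pi_*T_{P/Y}=\mathcal End(\cV)/\cO_Y$, and the higher direct images vanish. We have
\[\mathcal End(\cV)/\cO_Y\cong(\cS\otimes W)\oplus(\cS^*\otimes W^*)\oplus\bigl((\cO_Y\oplus\mathcal End_0(\cS))\otimes\mathfrak{gl}(W)\bigr).\]
By Lemma \ref{lem:Bott} and \eqref{eq:TY}, it follows that $H^i(P,T_P)=0$ for $i>0$, and that
\[H^0(P,T_P)=(\Sigma\otimes W)\oplus\mathfrak{gl}(W)\oplus\so(V).\]
Here $(\sigma_1,\sigma_2)\in\Sigma\otimes W$ generates the translation $s_i\mapsto s_i+t\sigma_i$. The other two summands come from the action of $\GL(W)\times\Spin(V)$ on $P$.

The line bundles $\cO(-1)$ and $\cO(-2)$ have no cohomology on the fibres $\bbP^4$ of $\pi$. So the relative Euler and tangent sequences show that $T_P\otimes\cN^{-1}$ has no cohomology. Therefore $H^i(\tX,T_P|_{\tX})=H^i(P,T_P)$ for all $i$.

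\emph{Step 2. The last term.} We have
\[\pi_*\cN=(\Sym^2\cV^*)(1)\cong\cO_Y(1)\oplus(\cS\otimes W^*)\oplus\bigl((\Sym^2\cS^*)(1)\otimes\Sym^2W^*\bigr)\oplus\cO_Y.\]
The third summand has no sections, by Lemma \ref{lem:Bott}(1). So every section of $\cN$ can be written uniquely as
\[\eta\,t^2+t\,(\sigma_1\wedge s_2+s_1\wedge\sigma_2)+c\,s_1\wedge s_2,\qquad\eta\in\Lambda,\ \sigma_i\in\Sigma,\ c\in\bbC.\]
Since $H^1(P,\cO_P)=0$, we obtain
\[H^0(\tX,\cN|_{\tX})=H^0(P,\cN)/\bbC f_\omega\cong\Lambda\oplus(\Sigma\otimes W),\]
where $s_1\wedge s_2$ corresponds to $(\omega,0)$.

\emph{Step 3. The connecting map.} The map $H^0(P,T_P)\to H^0(\tX,\cN|_{\tX})$ is given by differentiating $f_\omega$. An element $b\in\mathfrak{gl}(W)$ multiplies $s_1\wedge s_2$ by $\tr(b)$, while $s_1\wedge s_2$ and $t$ are invariant under $\Spin(V)$. Up to the sign conventions for the actions, the map is therefore
\[(\sigma,b,x)\longmapsto\bigl(\tr(b)\,\omega-x\cdot\omega,\ \sigma\bigr).\]
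By Definition \ref{def:regular}(b), its kernel is $\mathfrak{sl}(W)$. Its cokernel is $\Lambda/(\bbC\omega+\so(V)\cdot\omega)$. By \eqref{eq:normal} and Step 1, these spaces are $H^0(\tX,T_{\tX})$ and $H^1(\tX,T_{\tX})$. Finally, the Kodaira--Spencer map is, up to sign, the restriction to $\Lambda$ of the connecting map of \eqref{eq:normal}. Hence it is surjective.
\end{proof}

\subsection{Automorphisms and moduli}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose any $\omega\in\Lambda^\circ$ (Lemma \ref{lem:nonempty}) and put $X=X_\omega$. By Lemma \ref{lem:smooth} and Proposition \ref{prop:contraction}, $X$ is a Fano manifold of Picard number one with the stated dimension and index. The faithful action of $\SL(W)$ on $\tX$ descends to $X$. So $\Aut^0(X)=\SL(W)$ by Proposition \ref{prop:cohomology}. The Futaki invariant is a character of the Lie algebra $\mathfrak{sl}(W)$, hence it is zero. Statement (2) is \eqref{eq:slopes} together with Proposition \ref{prop:HN}.
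\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
The first assertion has just been proved.

\emph{Proof of (1).} The $\tX_{\omega'}$ form a smooth family over $\Lambda^\circ$, which contains the divisor $E\times\Lambda^\circ$. By the criterion of Fujiki and Nakano, this divisor can be blown down onto $B\times\Lambda^\circ$. The resulting manifold is proper over $\Lambda^\circ$. Its projection to $\Lambda^\circ$ is a submersion, since this is true both on $B\times\Lambda^\circ$ and on the complement. Its fibres are the $X_{\omega'}$.

The Kodaira--Spencer classes of the two families have the same image in $H^1(\tX,\varphi^*T_X)$. By Lemma \ref{lem:blowup} and Proposition \ref{prop:cohomology}, the Kodaira--Spencer map of $(X_{\omega'})$ is therefore surjective at $\omega$. By the completeness theorem \cite{KS58}, this family contains every small deformation of $X_\omega$. The formula for $h^1$ follows from Proposition \ref{prop:cohomology}, because Definition \ref{def:regular}(b) gives $\dim(\bbC\omega+\so(V)\cdot\omega)=m(2m+1)+1$.

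\emph{Proof of (2).} The action of $\GL(W)\times\Spin(V)$ on $P$ preserves $E$ and its fibration over $B$. It carries $\tX_\omega$ to $\tX_{\omega'}$ for every $\omega'\in\bbC^*\cdot\SO(V)\cdot\omega$. This proves one implication.

Conversely, an isomorphism $\psi\colon X_\omega\to X_{\omega'}$ preserves $\cO(1)$ and conjugates the groups $\Aut^0$. Since $\SL_2$-linearizations are unique, it identifies the rings of invariant sections. By Lemma \ref{lem:sections}(2), both of these rings are
\[\bigoplus_{j\geq0}M_{j,0}=\bigoplus_{j\geq0}H^0(Y,\cO_Y(j)).\]
By \eqref{eq:TY}, a graded automorphism of this ring acts on its degree one part $\Lambda$ through $\bbC^*\cdot\SO(V)$. The invariant section $\omega$ vanishes exactly along the prime divisor $D$ from the proof of Proposition \ref{prop:contraction}. Points of $X^\circ\setminus D^\circ$ have trivial stabilizer in $\SL(W)$, while points of $D^\circ$ have stabilizers of positive dimension. So $D$ is intrinsic, and $\psi^*\omega'\in\bbC^*\omega$. The result follows.
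\end{proof}

\section{The K\"ahler--Ricci flow}\label{sec:flow}

\subsection{Optimal degenerations}
Let $M$ be a klt Fano variety, and let $v$ be a real valuation of $\bbC(M)$, possibly trivial, with finite log discrepancy $A_M(v)$. Choose a basis $(e_i)$ of $H^0(M,-rK_M)$ compatible with the filtration defined by $v$. As $r\to\infty$, the distribution of the numbers $v(e_i)/r$ converges to a probability measure $\nu_v$. Put
\[\tilde\beta_M(v)=A_M(v)+\log\int e^{-\lambda}\,d\nu_v(\lambda).\]
A positive multiple $v$ of a divisorial valuation is called \emph{special} if the associated graded ring of the anticanonical ring is finitely generated and defines a klt Fano variety $M_v$. The grading by $v$ then gives a vector field $\eta_v$ on $M_v$.

By \cite{Bam18,CW20,CSW18}, the normalized K\"ahler--Ricci flow on a Fano manifold converges in the Gromov--Hausdorff sense to a K\"ahler--Ricci soliton on a klt Fano variety. This limit can be found algebraically.

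\begin{thm}[\cite{HL24,BLXZ23}]\label{thm:HL}
Let $M$ be a klt Fano variety.
\begin{enumerate}
\item The function $\tilde\beta_M$ has a unique minimizer.
\item A special valuation $v$ is the minimizer if and only if the pair $(M_v,\eta_v)$ is K-semistable.
\item In that case $(M_v,\eta_v)$ has a unique K-polystable degeneration. If $M$ is smooth, this degeneration is the limit of the normalized K\"ahler--Ricci flow for any initial metric in $c_1(M)$.
\end{enumerate}
\end{thm}

\subsection{The divisor at infinity}
Let $\omega\in\Lambda^\circ$ or $\omega=0$. By Proposition \ref{prop:contraction}, we have $A_{X_\omega}(\ord_E)=m$. By Lemma \ref{lem:sections}(2), the measure $\nu=\nu_{\ord_E}$ does not depend on $\omega$.

\begin{lemma}\label{lem:mean}
We have $\int\lambda\,d\nu(\lambda)>m$.
\end{lemma}

\begin{proof}
For $0\leq a\leq j$, the bundle $(\Sym^a\cS^*)(j)\cong(\Sym^a\cS)(j-a)$ is irreducible, with dominant highest weight $(j-\frac a2,\dots,j-\frac a2,\frac a2)$. By Bott's theorem and Weyl's dimension formula, $\dim M_{j,a}$ is a polynomial in $(j,a)$. Its part of top degree is a positive multiple of
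\[a^2\,j^{m-1}(j-a)^{m-1}\left(j-\frac a2\right)^{m(m-1)/2}.\]
Indeed, one factor $a$ comes from $\Sym^aW^*$ and one from the root $\varepsilon_m$. The next two factors come from the roots $\varepsilon_i\pm\varepsilon_m$. The last comes from the roots $\varepsilon_i$ and $\varepsilon_i+\varepsilon_k$ with $i,k<m$.

Put $u=a/j$. Since $-K_X=\cO_X(m+2)$, the measure $\nu$ is the law of $(m+2)(1-u)$, where $u\in[0,1]$ has density proportional to
\[g(u)=u^2(1-u)^{m-1}(1-u/2)^{m(m-1)/2}.\]
Extend $g$ by zero to $[0,\infty)$, and put
\[\kappa=(m-1)+\frac{m(m-1)}4=\frac{(m-1)(m+4)}4.\]
Taking logarithmic derivatives shows that $g(u)/(u^2e^{-\kappa u})$ is non-increasing. So the mean of $u$ is at most the mean for the density $u^2e^{-\kappa u}$ on $[0,\infty)$, which is
\[\frac3\kappa=\frac{12}{(m-1)(m+4)}<\frac2{m+2}.\]
The last inequality is equivalent to $m^2-3m-16>0$, which holds for $m\geq6$. Hence $\int\lambda\,d\nu>(m+2)-2=m$.
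\end{proof}

\begin{prop}\label{prop:X0}
The variety $X_0$ is a singular klt Fano variety. The minimizer of $\tilde\beta_{X_0}$ is $c_0\ord_E$ for some $c_0>0$.
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{lem:smooth} and Proposition \ref{prop:contraction}(2).

The group $\Gamma=\GL(W)\times\Spin(V)$ acts on $X_0$. The blow-up of $\tX_0$ along $\{s=0\}$ is a $\bbP^1$-bundle over $E=\Phi\times\bbP^1$. It has two disjoint sections, namely $E$ and the exceptional divisor $E'$. These two sections and their complement are the only $\Gamma$-orbits. The minimizer is unique, hence $\Gamma$-invariant, so its centre on this model is the closure of an orbit. Thus it is one of the valuations
\[v_c=c\ord_E\quad(c\geq0),\qquad v_c=-c\ord_{E'}\quad(c<0).\]

Since $X_0$ has transversal three-dimensional ordinary double points, we have $A_{X_0}(\ord_{E'})=2$. The decomposition in Lemma \ref{lem:sections}(2) is compatible with $\ord_{E'}$, which takes the value $a$ on $M_{j,a}t^{j-a}$. So $\nu_{\ord_{E'}}$ is the image of $\nu$ under $\lambda\mapsto m+2-\lambda$. It follows that, for every real $c$,
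\[\tilde\beta_{X_0}(v_c)=\log\int e^{c(m-\lambda)}\,d\nu(\lambda).\]
This function of $c$ is convex and vanishes at $c=0$. By Lemma \ref{lem:mean}, its derivative at $0$ is negative. So it is non-negative for $c\leq0$ and negative for small $c>0$. Hence the minimum is attained at some $c_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
The Futaki invariant of $X_\omega$ vanishes and $b_2(X_\omega)=1$. So a K\"ahler--Ricci soliton or an extremal metric on $X_\omega$ would be K\"ahler--Einstein. Then $T_{X_\omega}$ would be semi-stable, contrary to \eqref{eq:slopes}.

By Lemma \ref{lem:sections}(3), the valuation $c_0\ord_E$ is special both on $X_0$ and on $X_\omega$, and it gives the same pair $(X_0,\eta)$ in the two cases. Proposition \ref{prop:X0} and Theorem \ref{thm:HL}(2), applied to $X_0$, show that $(X_0,\eta)$ is K-semistable. Now apply Theorem \ref{thm:HL}(2) and (3) to $X_\omega$. We find that the limit of the flow on $X_\omega$ is the K-polystable degeneration of $(X_0,\eta)$. This variety does not depend on $\omega$ or on the initial metric. It is singular, because $X_0$ is singular and smoothness is an open condition in flat proper families.
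\end{proof}

\end{document}
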